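# The Stefan problem with memory: global solutions and regularity of the free boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-phase Stefan problem for heat equations that are nonlocal in time, with a general memory kernel and in any dimension. We prove that there is a unique global solution and that its interface is sharp. Outside a closed singular set the interface is $C^1$ and the Stefan condition holds pointwise. The singular set has parabolic dimension at most $n-1$, and for $n\le 3$ it is empty at almost every time. On the line we obtain global classical solutions, which solves a problem posed by Ascione, Patie and Toaldo. The main tool is a convexity inequality, proved by the maximum principle, which replaces the frequency formulas of the classical theory.

## 1. Introduction

### 1.1 The problem

Throughout, the memory kernel satisfies:

**(K)** $k\in L^1_{\rm loc}[0,\infty)$ is nonincreasing, $k(\infty)=0$, and $k*\ell=1$ on $(0,\infty)$ for some $\ell\in L^1_{\rm loc}[0,\infty)$.

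Put $\partial_t^ku=\partial_t[k*(u-u|_{t=0})]$. The kernel $t^{-\alpha}/\Gamma(1-\alpha)$ gives the Caputo derivative. Tempered and distributed-order kernels also satisfy (K). So do all kernels in [APT], where $k$ is the Lévy tail of a subordinator and $\ell$ is its potential density.

Ascione, Patie and Toaldo [APT] solved the equation $\partial_t^ku=u_{xx}$ with a prescribed moving boundary. Their stated goal was existence and uniqueness, for general kernels, in the Stefan problem

$$
\begin{gathered}
\partial_t^ku=u_{xx}\ \ (x<\varphi(t)),\qquad u=0\ \ (x\ge\varphi(t)),\\
\varphi'(t)=-u_x(t,\varphi(t)-),\qquad u(0,\cdot)=u_0,\qquad \varphi(0)=b.
\end{gathered}\tag{1.1}
$$

Their factor $\frac12$ in front of $u_{xx}$ is removed by rescaling $x$ and $u$.

We work in $\mathbb R^n$. Let $\Omega_0$ be a nonempty open set and $\chi_0=\mathbf 1_{\Omega_0}$. Let $u_0$ be bounded, continuous and positive in $\Omega_0$, and zero elsewhere. With $\chi$ denoting the liquid fraction, we consider two models:

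$$
\partial_t\big[k*(u-u_0)+\chi-\chi_0\big]=\Delta u, \tag{S}
$$

$$
\partial_t\big[k*(u-u_0+\chi-\chi_0)\big]=\Delta u. \tag{E}
$$

Model (S) is the weak form of (1.1). Model (E) expresses conservation of enthalpy with a memory flux [RBT, KR]. For (E) we also assume that $\ell$ is locally bounded on $(0,\infty)$, as it is for the Caputo, tempered and distributed-order kernels.

A *weak solution* is a pair $(u,\chi)$ on $(0,\infty)\times\mathbb R^n$ such that:

- $u\ge0$ is bounded on bounded time intervals;
- $\chi_0\le\chi\le1$, $\chi$ is nondecreasing in $t$, and $\chi=1$ where $u>0$;
- the equation holds in distributions on $\mathbb R^{1+n}$, with $u$ and the bracket extended by zero to $t<0$.

Set $m=1$ for (S) and $m=\ell$ for (E), and put $w=m*u$. In both models the heat flux is $q=-\nabla\partial_tw$.

### 1.2 Previous results

For (E) with $n=1$ and the Caputo kernel, Kubica and Ryszewska [KR] constructed a self-similar solution. Krasnoshchok [Kr] proved local-in-time classical solvability of a one-dimensional problem with Riemann–Liouville derivatives. Generalized solutions are known for abstract Volterra equations [G] and for time-fractional obstacle problems [LS, dTQR].

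To our knowledge, there was no global classical existence theorem for general data in either model, even for $n=1$ and the Caputo kernel. We also know of no regularity theory for the free boundary of weak solutions when $n\ge2$.

Without memory, the weak theory goes back to [D, FK]. Caffarelli proved the dichotomy between regular and singular points [C1] and the Lipschitz continuity of the melting time [C2]. Figalli, Ros-Oton and Serra [FRS] proved that the singular set has parabolic dimension at most $n-1$, and that in $\mathbb R^3$ it is empty at almost every time. Colombo [Co] reached $\mathbb R^4$. See [CKM, CCT] for the Hele-Shaw and thin Stefan problems. The estimates in [FRS, Co] rely on parabolic scaling and frequency formulas. A general memory kernel has no scaling.

### 1.3 Results

Theorems 1–3 and Corollary 4 hold for both models.

**Theorem 1.** *There is exactly one weak solution. It satisfies $0\le u\le\|u_0\|_\infty$. The function $w$ is continuous and nondecreasing in $t$, and $\chi=\mathbf 1_{\{w>0\}}$ a.e. For $t>0$, the liquid region $\Omega(t)=\{w(t,\cdot)>0\}$ contains $\Omega_0$ and lies within a finite distance of it. Two solutions with the same $\Omega_0$ satisfy $|w-\tilde w|\le\|u_0-\tilde u_0\|_\infty\int_0^tm$.*

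We call $\{w>0\}$ the liquid and $\{w=0\}$ the ice. Put

$$
O=\mathbb R^n\setminus\overline{\Omega_0},\qquad \tau(x)=\inf\{t:w(t,x)>0\},\qquad \mathcal M=\{x\in O:\tau(x)<\infty\}.
$$

The free boundary at time $t>0$ is $\Gamma_t=\partial\Omega(t)\cap O$.

**Theorem 2.** *The set $\mathcal M$ is open, $\tau$ is locally Lipschitz on it, and $\Gamma_t=\{x\in\mathcal M:\tau(x)=t\}$. Moreover $\mathcal M$ is the disjoint union of an open set $\mathcal R$ of regular points and a set $\Sigma$ of singular points, with the following properties.*

*(a) On $\mathcal R$, $\tau$ is $C^1$ and $\nabla\tau\neq0$. If $x_0\in\mathcal R$ and $(t,x)\to(\tau(x_0),x_0)$ within the liquid, then*

$$
u(t,x)\to0,\qquad q(t,x)\to\frac{\nabla\tau(x_0)}{|\nabla\tau(x_0)|^2}.
$$

*The last vector is the velocity of $\Gamma_t$, so the Stefan condition holds pointwise.*

*(b) If $x_0\in\Sigma$, the ice at time $\tau(x_0)$ has Lebesgue density zero at $x_0$.*

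**Theorem 3.**

*(a) For each compact $X\subset\mathcal M$ there is $C$ such that*

$$
\tau(y)\le\tau(x)+C|x-y|^2\qquad(x\in\Sigma\cap X,\ y\in X).
$$

*(b) If $n=1$, $\Sigma$ is countable. If $n\ge2$, it is covered by countably many Lipschitz hypersurfaces and an $\mathcal H^{n-1}$-null set.*

*(c) If $n=2$ or $3$, the set of singular times satisfies $\mathcal H^{(n-1)/2}(\tau(\Sigma))=0$. If $n\ge4$, then $\mathcal H^{n-3}(\Sigma\cap\Gamma_t)=0$ for almost every $t$.*

By (a) and (b), the set $\{(\tau(x),x):x\in\Sigma\}$ has Hausdorff dimension at most $n-1$ in the parabolic metric $|x|+|t|^{1/2}$.

**Corollary 4.** *Let $\Omega_0$ be bounded, with an interior tangent ball at each boundary point. Then $\partial\Omega(t)=\Gamma_t$ for all $t>0$. If $n\le3$, the whole free boundary is regular for all $t$ in an open subset of $(0,\infty)$ of full measure. If $\Omega_0$ is convex, it is regular for every $t>0$, in every dimension.*

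A *classical solution* of (1.1) is a pair with $\varphi\in C[0,\infty)\cap C^1(0,\infty)$ and $u\ge0$ bounded and continuous on $[0,\infty)\times\mathbb R$. We require $\partial_t^ku$ and $u_{xx}$ to be continuous in $\{t>0,\,x<\varphi(t)\}$, and $u_x$ to be continuous up to $x=\varphi(t)$ for $t>0$.

**Corollary 5.** *Let $u_0$ be bounded and Lipschitz on $\mathbb R$, positive on $(-\infty,b)$ and zero on $[b,\infty)$. For every kernel satisfying (K), problem (1.1) has a unique global classical solution. It satisfies $0<\varphi'\le\operatorname{Lip}(u_0)$.*

Two planar fronts given by Corollary 5 can collide along a hyperplane with finite positive speed. Hence the dimension $n-1$ is optimal, and $\tau$ need not be $C^1$ on all of $\mathcal M$. We do not prove higher smoothness on $\mathcal R$, nor the analogue of [Co] for $n=4$.

The main new tool is Proposition 4.2. A special case is

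$$
w\big(t,(1-\lambda)x+\lambda y\big)\le(1-\lambda)\,w(t,x)+\lambda\, w\big(t+C|x-y|^2,y\big),\qquad 0\le\lambda\le1. \tag{1.2}
$$

It gives Theorem 3(a) at all singular points at once, without stratification or second blow-ups. A second ingredient, Lemma 6.1, shows that the memory term decays like a power at $\mathcal H^{n-1}$-almost every point. For this reason no Hölder or Dini condition on the kernel is needed.

## 2. The linear operator

Write $k(t)=\nu((t,\infty))$ and

$$
K(t)=\int_0^tk=\int_0^\infty\min(s,t)\,\nu(ds).
$$

By (K), $k$ is unbounded, so $\nu$ has infinite mass. For functions defined and bounded at all past times, set

$$
\mathcal Dz(t)=\int_0^\infty\big(z(t)-z(t-s)\big)\,\nu(ds),\qquad L=\mathcal D-\Delta ,
$$

understood in distributions when $z$ is not smooth. The operator $L$ is local in $x$ and commutes with translations and mollification. If $z=0$ for $t<0$, then $\mathcal Dz=\partial_t(k*z)$. If $0\le\eta\le1$ and $|\eta'|\le1/h$, then

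$$
\int_0^\infty|\eta(t)-\eta(t-s)|\,\nu(ds)\le K(h)/h. \tag{2.1}
$$

Let $\sigma$ be the driftless subordinator with Lévy measure $\nu$. Its Laplace exponent is $\Phi(\lambda)=\lambda\int_0^\infty e^{-\lambda t}k(t)\,dt$, and $\Phi(\infty)=\infty$. Let $p_\rho$ be the kernel of $e^{\rho\Delta}$, and define

$$
G(dt,dx)=\int_0^\infty \mathbb P(\sigma_\rho\in dt)\,p_\rho(x)\,dx\,d\rho .
$$

The Laplace–Fourier transform of $G$ is $1/(\Phi(\lambda)+|\xi|^2)$, so $LG=\delta$. Its time marginal is a convolution inverse of $k$ in the sense of (K), and so equals $\ell(t)\,dt$. Thus $\ell\ge0$, and $G$ is absolutely continuous and integrable on bounded time strips. Differentiating $p_\rho$ gives

$$
\int_0^\infty|\nabla^jG(t,x)|\,dt\le\int_0^\infty|\nabla^jp_\rho(x)|\,d\rho\le C|x|^{2-n-j}\qquad(j=1,2,\ x\ne0). \tag{2.2}
$$

Convolutions with $G$ are taken in space and time.

**Lemma 2.1 (maximum principle).** *Let $U\subset\mathbb R^n$ be open, and let $z$ be bounded and continuous on $(-\infty,T]\times\overline U$. Suppose that $z\le0$ on $(-\infty,T]\times\partial U$ and for all sufficiently negative $t$. If $Lz\le0$ in $\{z>0,\ t<T\}$, then $z\le0$.*

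*Proof.* Translate time so that $z\le0$ for $t\le1$. The function

$$
\psi=(1+|x|^2)^{1/2}+(n+1)\int_0^{t_+}\ell
$$

satisfies $L\psi\ge1$ for $t>0$. Suppose $z(t_1,x_1)>0$ with $t_1<T$. For small $\varepsilon>0$, the function $Z=z-\varepsilon\psi$ is positive there. The set $\{Z\ge0,\ t\le t_1\}$ is a compact subset of $\{z>0,\ t<T\}$. Hence a sufficiently fine mollification $\tilde Z$ attains its maximum over $\{t\le t_1\}$ at a point where $L\tilde Z\le-\varepsilon$. At that point $\mathcal D\tilde Z\ge0$ and $\Delta\tilde Z\le0$, a contradiction. ∎

Write $P_r=P_r(t_0,x_0)=(t_0-r^2,t_0)\times B_r(x_0)$.

**Lemma 2.2 (interior estimate).** *Let $0<r\le1$. Suppose $|z|\le N$ on $(-\infty,t_0)\times B_r(x_0)$ and $|Lz|\le N/r^2$ in $P_r$. Then $z$ and $\nabla z$ are uniformly continuous in $P_{r/2}$, and $|\nabla z|\le CN/r$ there, with $C=C(n,k)$.*

*Proof.* Take a standard cutoff $\phi=\eta(t)\zeta(x)$ that equals $1$ on $P_{3r/4}$ and vanishes near the bottom and sides of $P_r$. For $t<t_0$ we have $L(\phi z)=h_0+\operatorname{div}h_1$, where

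$$
h_0=\phi Lz+z\Delta\phi+\zeta\int_0^\infty(\eta(t)-\eta(t-s))\,z(t-s,x)\,\nu(ds),\qquad h_1=-2z\nabla\phi .
$$

Both vanish outside $P_r$. By (2.1), $|h_0|\le CN/r^2$. Also $|h_1|\le CN/r$, and $h_1=0$ for $|x-x_0|<3r/4$.

Now $\phi z=G*h_0+\nabla G*h_1$ for $t<t_0$, and (2.2) gives the gradient bound. On $P_{r/2}$, both $z$ and $\nabla z$ are sums of convolutions of integrable kernels with bounded functions. They are therefore uniformly continuous. ∎

## 3. Proof of Theorem 1

We adapt the transformation of Duvaut [D] and the usual penalization method [FK]. Put $a=k*m$ and $A(t)=\int_0^tm$, both zero for $t\le0$. For $t>0$ we have $a=K$ in (S) and $a=1$ in (E). So $a$ is nondecreasing, and $\mathcal DA=a$. Convolving with $m$ shows that either model is equivalent to

$$
Lw=a(t)u_0-(\chi-\chi_0), \tag{3.1}
$$

with $w$ and the right side equal to zero for $t<0$.

**Uniqueness and stability.** For any weak solution, $w$ is continuous by Lemma 2.2. Since $\chi$ is nondecreasing, $\chi=1$ a.e. on $\{w>0\}$. Given two solutions, put $z=w-\tilde w-\|u_0-\tilde u_0\|_\infty A$. On $\{z>0\}$ we have $w>0$, so $Lz\le\tilde\chi-1\le0$. Lemma 2.1 gives $z\le0$. This proves the stability estimate. It also proves uniqueness, since $w$ determines $u$ and $\chi$.

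**Existence.** Let $\beta_\varepsilon(r)=\min(1,r_+/\varepsilon)$. Consider

$$
w_\varepsilon=G*\big(au_0-(1-\chi_0)\beta_\varepsilon(w_\varepsilon)\big)
$$

among continuous functions vanishing for $t\le0$. The right side is a contraction in the norm $\sup e^{-\lambda t}|w_\varepsilon|$ once $\varepsilon\Phi(\lambda)>1$. So there is a global solution. With $N=\|u_0\|_\infty$ and $h>0$, apply Lemma 2.1 to each of

$$
w_\varepsilon(t)-w_\varepsilon(t+h),\qquad w_\varepsilon(t+h)-w_\varepsilon(t)-N\big(A(t+h)-A(t)\big),\qquad w_{\varepsilon'}-w_\varepsilon\ \ (\varepsilon'<\varepsilon).
$$

Each is a subsolution where it is positive, by the monotonicity of $a$ and $\beta_\varepsilon$. So all three are nonpositive.

Therefore $w_\varepsilon$ decreases to a limit $w\ge0$ as $\varepsilon\downarrow0$. Along a subsequence, $\beta_\varepsilon(w_\varepsilon)$ converges weakly-$*$ to some $\beta\in[0,1]$, with $\beta=1$ on $\{w>0\}$. We have $Lw=au_0-(1-\chi_0)\beta$. By Lemma 2.2 we may take $w$ and $\nabla w$ continuous. Moreover

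$$
0\le\partial_tw\le Nm,\qquad 0\le\mathcal Dw=k*\partial_tw\le Na .
$$

Since $w$ is locally Lipschitz in $t>0$, the function $\mathcal Dw$ is continuous for $t>0$. It vanishes on $\{w=0\}$. Also $\Delta w$ is locally bounded, so $w(t,\cdot)\in W^{2,p}_{\rm loc}$ for all $p<\infty$.

If $w(t,x)=0$ with $t>0$ and $x\in\Omega_0$, then $\Delta w=\mathcal Dw-au_0<0$ near $x$. This is impossible at a minimum, so $\Omega_0\subset\Omega(t)$. On $\{w=0\}$ we have $Lw=0$ a.e., and hence $\beta=0$ a.e. there. Thus (3.1) holds with $\chi=\mathbf 1_{\{w>0\}}$. Taking $u=\partial_tw$ for (S), and $u=\mathcal Dw$ for (E), gives a weak solution with $0\le u\le N$.

**Finite propagation.** We have

$$
\Delta w(t,\cdot)=\mathbf 1_{\Omega(t)}+\mathcal Dw(t,\cdot)\quad\text{in }O. \tag{3.2}
$$

This holds for a.e. $t$, and then for every $t$ by taking limits from the left. Suppose $w(t,x)>0$ and $\overline B_r(x)\subset O$. The function $w(t,y)-|y-x|^2/2n$ is subharmonic in $\Omega(t)\cap B_r(x)$, which gives

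$$
\max_{\overline B_r(x)}w(t,\cdot)\ge r^2/2n. \tag{3.3}
$$

By continuity, (3.3) also holds for $t=\tau(x)$. Since $w\le NA$, we get $\operatorname{dist}(x,\Omega_0)^2\le2nNA(t)$ on $\Omega(t)$. ∎

In particular, on compact subsets of $O$ the function $w$ vanishes for small times. Write $v=\partial_tw$. On $(-\infty,T]\times X$, with $X\subset O$ compact, there is therefore $M$ such that

$$
Lw=-\mathbf 1_{\{w>0\}},\qquad 0\le v\le M,\qquad 0\le\mathcal Dw\le MK(w/M). \tag{3.4}
$$

The last bound follows from $w(t)-w(t-s)\le\min(Ms,w(t))$.

## 4. The convexity inequality

Sections 4–6 take place over compact subsets of $O$, for times bounded above. Constants may depend on the compact set, the time bound and the solution.

**Lemma 4.1.** *The Hessian $\nabla^2w$ is locally bounded. In the liquid, $v$, $\nabla v$ and $\nabla^2w$ are continuous, and $v>0$.*

*Proof.* In the liquid, $Lv=L\partial_iw=0$. Continuity follows from Lemma 2.2.

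Let $w(t,x)>0$ and $r=\min(r_0,\sqrt{w(t,x)})$, with $r_0$ small and fixed. Since $\Delta w$ is bounded, the elliptic Harnack inequality gives $w(t,\cdot)\le Cr^2$ in $B_{2r}(x)$. By monotonicity, the same bound holds at all earlier times. The elliptic gradient estimate then gives $|\nabla w|\le Cr$ on $(-\infty,t]\times B_r(x)$.

Since also $v\le M$ and $w(t,x)\ge r^2$, the set $P_{cr}(t,x)$ lies in the liquid for a fixed small $c$. Lemma 2.2, applied to $\partial_iw$, gives $|\nabla^2w(t,x)|\le C$. On the ice, $\nabla^2w=0$ a.e.

Now suppose $v(t_0,x_0)=0$ with $t_0>\tau(x_0)$. Let $s\in\operatorname{supp}\nu$ with $0<s<t_0-\tau(x_0)$. We claim that $v(t_0-s,x_0)=0$.

Let $v^\delta$ be a mollification of $v$, and put

$$
Z=v^\delta+\varepsilon\big(\min(1,|t-t_0|^2)+|x-x_0|^2\big).
$$

Minimize $Z$ over $(-\infty,t_0+1]\times\overline B_{r_0}(x_0)$. As $\delta\to0$, the minimum tends to $0$ and the minimum points tend to $(t_0,x_0)$. Near that point $LZ\ge-C\varepsilon$. If the claim failed, then at a minimum point we would have $LZ\le\mathcal DZ\le-c\,\nu(J)<0$. Here $J$ is an interval around $s$, and $c$ and $J$ do not depend on $\varepsilon$. For small $\varepsilon$ this is a contradiction.

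Since $\nu$ has infinite mass, $s$ can be taken arbitrarily small. Iterating the claim and using continuity gives $v(\cdot,x_0)=0$ on $(\tau(x_0),t_0]$. Then $w(t_0,x_0)=0$, which is false. ∎

A *cylinder* is a set $(-\infty,T]\times\overline B$, with $B$ a ball. Call a bounded continuous function $z$ on a cylinder *admissible* if

$$
Lz\le0\ \text{ in the liquid},\qquad z\le0\ \text{ on the ice}.
$$

The functions $\pm\partial_iw$ are admissible. By (3.4), so is $w$ minus any convex combination of translates of $w$. In particular, $v_h=(w(t,x)-w(t-h,x))/h$ is admissible for $h>0$.

**Proposition 4.2.** *Let $X\subset O$ be compact and $T>0$. There are $C_*,r_*>0$ with the following property. Take finitely many $\lambda_i\ge0$ with $\sum\lambda_i=1$, vectors $|\xi_i|\le r_*$, and numbers $0\le h_i\le1$. If*

$$
\sum\lambda_ih_i\ge C_*\varepsilon,\qquad\text{where}\quad\varepsilon=\Big|\sum\lambda_i\xi_i\Big|+\sum\lambda_i|\xi_i|^2,
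$$

*then*

$$
w(t,x)\le\sum\lambda_i\,w(t+h_i,x+\xi_i)\qquad(t\le T,\ x\in X).
$$

*Proof.* Choose $\rho>0$ so that the closed $2\rho$-neighbourhood $X'$ of $X$ lies in $O$. Put $\delta=\rho^2/4n$. By Lemma 4.1, $v\ge c>0$ on the compact set

$$
\{(t,x):t\le T+1,\ x\in X',\ w(t,x)\ge\delta/2\}.
$$

Choose $r_*\le\rho$ with $r_*|\nabla w|\le\delta/2$ on $(-\infty,T]\times X'$.

Fix $x_1\in X$ and work in $(-\infty,T]\times\overline B_\rho(x_1)$. The function

$$
z=w(t,x)-\sum\lambda_iw(t+h_i,x+\xi_i)
$$

is admissible. The Hessian bound and Taylor's formula give

$$
w(t,x)-\sum\lambda_iw(t,x+\xi_i)\le C_1\varepsilon .
$$

Since $w$ is nondecreasing in time, $z\le C_1\varepsilon$ everywhere. Where $w(t,x)\ge\delta$, we have $w(t,x+\xi_i)\ge\delta/2$, and so

$$
z\le C_1\varepsilon-c\sum\lambda_ih_i\le(C_1-cC_*)\varepsilon .
$$

We now add the auxiliary function that Caffarelli uses for directional monotonicity [C2, C3]. Put

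$$
Z=z+\frac{C_1\varepsilon}{\delta}\Big(w-\frac{|x-x_1|^2}{2n}\Big).
$$

This function is admissible. On the lateral boundary, $|x-x_1|^2/2n=2\delta$. At lateral points with $w\le\delta$ we get $Z\le C_1\varepsilon-C_1\varepsilon=0$. At those with $w\ge\delta$ we get

$$
Z\le\big(C_1-cC_*+C_1\delta^{-1}\sup w\big)\varepsilon\le0
$$

if $C_*$ is large. Lemma 2.1 gives $Z\le0$. Evaluating at $x_1$ gives $z(t,x_1)\le0$. ∎

For nearby $x$ and $y$, inequality (1.2) follows with $C=C_*$. Take weights $1-\lambda$ and $\lambda$, vectors $\xi_1=-\lambda(y-x)$ and $\xi_2=(1-\lambda)(y-x)$, and $h_1=0$, $h_2=C_*|x-y|^2$.

**The melting time.** A single translate gives $w(t,x)\le w(t+2C_*|\xi|,x+\xi)$ for small $\xi$. Hence

$$
|\nabla w|\le2C_*v\ \text{ in the liquid},\qquad \tau(x+\xi)\le\tau(x)+2C_*|\xi|\ \text{ if }x\in X,\ \tau(x)<T. \tag{4.1}
$$

Thus $\mathcal M$ is open, $\tau$ is locally Lipschitz, and $\Gamma_t\subset\{\tau=t\}$. The reverse inclusion follows from (3.3).

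**Blow-ups.** For $x_0\in\mathcal M$, put $t_0=\tau(x_0)$ and $w_r(x)=r^{-2}w(t_0,x_0+rx)$. By Lemma 4.1, these functions are precompact in $C^1_{\rm loc}$ as $r\to0$. Their limits $W$ are called blow-ups. By (3.2)–(3.4), each satisfies

$$
W\ge0,\qquad \Delta W=\mathbf 1_{\{W>0\}}\ \text{ in }\mathbb R^n,\qquad \nabla^2W\in L^\infty,\qquad 0\in\partial\{W>0\}.
$$

We use Caffarelli's classical theorem [C3; see also PSU]: *every such $W$ is convex, and each blow-up of $W$ at $0$ is either a half-space solution $\frac12(x\cdot e)_+^2$, $|e|=1$, or a homogeneous quadratic polynomial.*

Let $\mathcal R$ be the set of points at which some blow-up of $w$ is a half-space solution, and let $\Sigma=\mathcal M\setminus\mathcal R$.

Let $W$ be a blow-up at $x_0\in\Sigma$. If the convex set $\{W=0\}$ had interior, any blow-up of $W$ would vanish on an open set and so be a half-space solution. By a diagonal argument it would also be a blow-up of $w$, which is excluded. So $\{W=0\}$ is a null set and $\Delta W=1$. By Liouville's theorem, $W$ is a homogeneous quadratic polynomial.

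It follows that $\Delta w_r\rightharpoonup1$. By (3.2) and (3.4), the ice has density zero at $x_0$. This proves Theorem 2(b).

## 5. Regular points

We prove that $\mathcal R$ is open and that Theorem 2(a) holds. Let $0\in\mathcal R$ and $t_0=\tau(0)$. After a rotation, $w_r\to\frac12(x_n)_+^2$ along a sequence $r\to0$. In this section, $r$ always belongs to that sequence.

**Lemma 5.1.** *Let $\varepsilon_0=1/8n$. There is $\kappa>0$ such that, for each $N$, the following holds for all small $r$. Suppose $z$ is admissible in $(-\infty,t_0+\kappa r^2]\times\overline B_{2r}$, that $z\le Nr$ there, and that $z\le\varepsilon_0r$ for $t\ge t_0-2\kappa r^2$. Then*

$$
z\le\partial_nw\qquad\text{for }|t-t_0|\le\kappa r^2,\ |x|\le r.
$$

*Proof.* For $|t-t_0|\le2\kappa r^2$ we have $|w(t)-w(t_0)|\le2M\kappa r^2$. Interpolating with the Hessian bound gives $|\nabla w(t)-\nabla w(t_0)|\le C\sqrt\kappa\,r$. Also $\frac12(x_n)_+^2-r(x_n)_+\le0$ in $B_{2r}$. We can therefore fix $\kappa$ so that, for small $r$,

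$$
w-r\partial_nw\le\varepsilon_0r^2\qquad\text{for }|t-t_0|\le2\kappa r^2,\ |x|\le2r .
$$

Since $w(t,0)=|\nabla w(t,0)|=0$ for $t\le t_0$, we also have $rz+w+r|\nabla w|\le C_2r^2$ on the whole cylinder, with $C_2=N+C$.

Fix $(t_1,x_1)$ with $|t_1-t_0|\le\kappa r^2$ and $|x_1|\le r$. On $(-\infty,t_1]\times\overline B_r(x_1)$ put

$$
Z=rz+w-r\partial_nw-\frac{|x-x_1|^2}{4n}-C_2r^2\min\Big(1,\frac{t_1-t}{\kappa r^2}\Big).
$$

Then $Z\le0$ on the ice, for $t\le t_1-\kappa r^2$, and on the lateral boundary. In the liquid, (2.1) gives

$$
LZ\le-1+\tfrac12+C_2K(\kappa r^2)/\kappa ,
$$

which is negative for small $r$. Lemma 2.1 gives $Z(t_1,x_1)\le0$, which proves the lemma. ∎

Since $\tau$ is continuous, every neighbourhood of $(t_0,0)$ contains the entire liquid part of some cylinder $(-\infty,T']\times\overline B_{\rho}$ with $T'>t_0$. We use this repeatedly.

**Step 1: Lipschitz bounds.** Fix one small $r$. Apply Lemma 5.1 to small multiples of $\pm\partial_iw$ and $v_h$, and let $h\to0$. Setting $v=0$ on the ice, we obtain

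$$
|\nabla w|+v\le C_3\,\partial_nw \tag{5.1}
$$

in a cylinder $\mathcal C$ containing $(t_0,0)$ in its interior. So $v$ is continuous in $\mathcal C$. For points in $\mathcal C$, integration along a segment gives

$$
w(t',y+\theta e_n)\ge w(t,x)\qquad\text{if }\theta\ge C_3(|t-t'|+|x-y|). \tag{5.2}
$$

The ice therefore contains a truncated cone at every nearby free boundary point. By Theorem 2(b) these points are regular. Hence $\mathcal R$ is open.

For a liquid point $(t,x)$ near $(t_0,0)$, let $d>0$ be the least number with $w(t,x-de_n)=0$. By (5.2), $d\le C(|x|+|t-t_0|)$, and $P_{cd}(t,x)$ lies in the liquid. The point $x-de_n$ is ice at all earlier times, so $|\nabla w|\le Cd$ on $(-\infty,t]\times B_d(x)$. Lemma 2.2 now gives:

> **(5.3)** Suppose $Lz=0$ in the liquid and $|z|\le\varepsilon\,\partial_nw$, in some cylinder containing $(t_0,0)$ in its interior. Then $|\nabla z|\le C\varepsilon$ at all liquid points sufficiently near $(t_0,0)$, with $C$ independent of $z$ and $\varepsilon$.

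In particular, after shrinking $\mathcal C$, the function $v$ is Lipschitz in $x$ on $\mathcal C$, uniformly in $t$.

**Step 2: time increments.** Let $\omega$ be a modulus of continuity of $v$ on $\mathcal C$. For small $s>0$ consider

$$
z_1=v(t-s,x)-v(t,x),\qquad z_2=v(t,x)-v(t-s,x+C_3se_n).
$$

We have $Lv=-\partial_t\mathbf 1_{\{w>0\}}\le0$, with equality in the liquid. So $z_1$ is admissible. By (5.2), $z_2$ is admissible in a smaller cylinder. Both are at most $\omega(Cs)$.

Lemma 5.1, at one fixed small $r$, gives $z_i\le C\omega(Cs)\,\partial_nw$ near $(t_0,0)$. Together with the Lipschitz bound in $x$, this yields

$$
|v(t,x)-v(t-s,x)|\le Cs+C\omega(Cs)\,\partial_nw(t,x). \tag{5.4}
$$

**Step 3: blow-up of $v$.** Put $\hat v_r(t,x)=r^{-1}v(t_0+r^2t,rx)$. These functions are locally bounded and Lipschitz in $x$, uniformly in $r$. By (5.4), their oscillation in time tends to zero on compact sets. Along a subsequence they converge locally uniformly to a function $v_*(x)$. By (4.1) and (5.1),

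$$
c(x_n)_+\le v_*\le C(x_n)_+ .
$$

In the liquid, $\Delta v=\partial_t(k*v)$. After rescaling, this reads

$$
\Delta\hat v_r=\partial_t\big[r^{-1}(k*v)(t_0+r^2t,rx)\big].
$$

For small $r$ it holds on any given compact subset of $\{t>0,\ x_n>0\}$. At the corresponding points, $v\le Cr$ throughout the past, and melting occurred at most $Cr$ units of time earlier. So the bracket is at most $CK(Cr)$, which tends to zero.

Hence $v_*$ is harmonic in $\{x_n>0\}$. By odd reflection and Liouville's theorem, $v_*=V(x_n)_+$ for some $V>0$.

**Step 4: conclusion.** By Step 1, $|\nabla w(t)-\nabla w(t_0)|\le C|t-t_0|$. Let $z$ be one of the functions $v-V\partial_nw$ or $\partial_iw$ with $i<n$. Along our subsequence, $z=o(r)$ on $\{|t-t_0|\le2\kappa r^2\}\times B_{2r}$, and $z=O(r)$ on the past of this set.

For any $\varepsilon>0$, apply Lemma 5.1 to $\pm z/\varepsilon$. It gives $|z|\le\varepsilon\,\partial_nw$ near $(t_0,0)$. By (5.3), $\nabla z\to0$ as $(t,x)\to(t_0,0)$ within the liquid. Since $\Delta w\to1$, we conclude that

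$$
\frac{\nabla w}{v}\to\frac{e_n}{V},\qquad \nabla^2w\to e_n\otimes e_n,\qquad \nabla v\to Ve_n .
$$

For small $\delta>0$, define $\tau_\delta$ near $0$ by $w(\tau_\delta(x),x)=\delta$. By the implicit function theorem, $\nabla\tau_\delta=-\nabla w/v$. By Dini's theorem, $\tau_\delta\to\tau$ uniformly. So the Lipschitz constant of $\tau+x_n/V$ on $B_\rho$ tends to zero with $\rho$.

Thus $\tau$ is strictly differentiable at every point of the open set $\mathcal R$, and is therefore $C^1$ there. Finally $\nabla\tau(0)=-e_n/V$, and

$$
q=-\nabla v\to-Ve_n=\nabla\tau(0)/|\nabla\tau(0)|^2 .
$$

Both $v$ and $\mathcal Dw$ tend to zero, so $u\to0$ in either model. This completes the proof of Theorem 2. ∎

## 6. Singular points

### 6.1 Proof of Theorem 3(a)

Apply (1.2) on a compact neighbourhood of $X$. Let $x\in\Sigma\cap X$ and $t=\tau(x)$. Suppose some $y$ close to $x$ satisfies $\tau(y)>t+C_*|x-y|^2$. By continuity, the same holds for all $y'$ in a ball around $y$.

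For each such $y'$, the right side of (1.2) vanishes. So the segment $[x,y']$ is ice at time $t$. These segments fill a set of positive density at $x$, which contradicts Theorem 2(b). When $|x-y|$ is not small, the estimate follows from the boundedness of $\tau$ on $X$. ∎

### 6.2 Proof of Theorem 3(b)

If $n=1$, the only possible blow-up at a singular point is $x^2/2$. Each singular point is then a strict local maximum of $\tau$, and there are countably many of these.

Now let $n\ge2$. The bound (3.4) gives only $\mathcal Dw\le CK(Cr^2)$ at distance $r$ from a free boundary point. This need not satisfy a Dini condition, so we improve it outside a small set.

**Lemma 6.1.** *For $\mathcal H^{n-1}$-a.e. $x_0\in\mathcal M$ there are $C,\gamma>0$ such that $\mathcal Dw(\tau(x_0),x)\le C|x-x_0|^\gamma$ for $x$ near $x_0$.*

*Proof.* Put $s=n-\frac32$. We use half-open dyadic cubes $Q$, with side $r_Q$, inside a fixed dyadic cube $Q_0\Subset\mathcal M$. For $x\in Q$, call $Q$ *thin for $x$* if the set $\{y\in Q:\tau(y)\ge\tau(x)\}$ can be covered by dyadic subcubes $Q_i$ with

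$$
\sum r_{Q_i}^s\le\tfrac12r_Q^s .
$$

Otherwise call $Q$ *thick for $x$*. Let $N_j(Q,x)$ count the cubes thick for $x$ among those containing $x$ with sides $r_Q,r_Q/2,\dots,2^{1-j}r_Q$. Put $N_j=0$ for $j\le0$.

*Step 1. For $\mathcal H^{n-1}$-a.e. $x\in Q_0$, we have $N_j(Q_0,x)\ge j/12$ for all large $j$.*

The points for which $Q$ is thin form a strict or non-strict superlevel set of $\tau$ in $Q$. So the exceptional set is Borel. Suppose it has positive $\mathcal H^{n-1}$ measure. By Frostman's lemma [Ma, Theorem 8.8], it carries a nonzero measure $\mu$ with $\mu(Q)\le r_Q^{n-1}$ for all $Q$. We show by induction on $j$ that, for all $Q$,

$$
\int_Q8^{-N_j(Q,x)}\,d\mu(x)\le2^{-j/2}r_Q^{n-1}. \tag{6.1}
$$

This is clear for $j\le0$. Let $j\ge1$. Applying the induction hypothesis to the children of $Q$, the points for which $Q$ is thick contribute at most

$$
\tfrac18\,2^n\,2^{-(j-1)/2}(r_Q/2)^{n-1}\le\tfrac12\,2^{-j/2}r_Q^{n-1}.
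$$

The other points form an increasing union of a sequence of sets $\{y\in Q:\tau(y)\ge\tau(x)\}$, with $Q$ thin for $x$. Cover one such set by cubes $Q_i$ of side $2^{-m_i}r_Q$, with $\sum2^{-m_is}\le\frac12$. Then $m_i\ge1$, and $N_j(Q,\cdot)\ge N_{j-m_i}(Q_i,\cdot)$ on $Q_i$. So this set contributes at most

$$
\sum_i2^{-(j-m_i)/2}\,2^{-m_i(n-1)}r_Q^{n-1}\le\tfrac12\,2^{-j/2}r_Q^{n-1}.
$$

Monotone convergence now gives (6.1).

It follows that $\mu\{N_j(Q_0,\cdot)<j/12\}\le C2^{-j/4}$. By the Borel–Cantelli lemma, the exceptional set is $\mu$-null, a contradiction.

*Step 2. Decay at thick scales.*

Let $x_0$ be as in Step 1. Put $t_0=\tau(x_0)$ and $F=\{w(t_0,\cdot)=0\}$. Let $S(R)$ be the supremum of $v$ on the liquid part of $(-\infty,t_0]\times\overline B_R(x_0)$.

Let $Q\ni x_0$ be small and thick for $x_0$, and put $R=nr_Q$. Frostman's lemma gives a measure on $F\cap\overline Q$ of mass at least $cR^s$ that gives mass at most $\rho^s$ to each ball of radius $\rho$. Since $s>n-2$, a multiple $\psi$ of its Green potential in $B_{2R}(x_0)$ is continuous, harmonic off $F$, zero on $\partial B_{2R}(x_0)$, and satisfies

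$$
0\le\psi\le1,\qquad \psi\ge c_n>0\ \text{ on }\overline B_R(x_0).
$$

For $t\le t_0$, the function $v_h$ vanishes on $F$. So Lemma 2.1 applies to $v_h-S(2R)(1-\psi)$. Letting $h\to0$ gives $S(R)\le(1-c_n)S(2R)$.

By Step 1, $S(R)\le CR^\gamma$ for some $\gamma>0$. Finally,

$$
\mathcal Dw(t_0,x)=(k*v)(t_0,x)\le K(t_0)\,S(|x-x_0|).\qquad∎
$$

**Lemma 6.2.** *At a singular point where the conclusion of Lemma 6.1 holds, the blow-up is unique.*

*Proof.* We use the elliptic formulas of Weiss [W] and Monneau [Mo]. Take $x_0=0$. Let $w_{r_j}\to p$ be a blow-up, and put $z_r=w_r-p$ and $Y_r=x\cdot\nabla z_r-2z_r=r\partial_rz_r$. In $B_1$ these functions are uniformly bounded, and

$$
\Delta z_r=-\mathbf 1_{\{w_r=0\}}+O(r^\gamma).
$$

On $\{w_r=0\}$ we have $z_r=-p\le0$ and $Y_r=0$. Define

$$
I(r)=\int_{B_1}|\nabla z_r|^2-2\int_{\partial B_1}z_r^2,\qquad H(r)=\int_{\partial B_1}z_r^2 .
$$

Integration by parts gives

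$$
rI'=2\int_{\partial B_1}Y_r^2-2\int_{B_1}Y_r\Delta z_r\ge-Cr^\gamma,
$$

$$
rH'=2I+2\int_{B_1}z_r\Delta z_r\ge2I-Cr^\gamma .
$$

Since $I(r_j)\to0$, the first inequality gives $I\ge-Cr^\gamma$. The second then shows that $H+Cr^\gamma$ is nondecreasing. Since $H(r_j)\to0$, we get $H(0+)=0$. All blow-ups at a singular point are homogeneous, so they all equal $p$. ∎

At such a point, $w(\tau(x_0),x_0+y)=p(y)+o(|y|^2)$. Since $\Delta p=1$, we have $p(e_i)>0$ for some $i$. So for some integer $j$,

$$
w(\tau(x_0),x_0+y)>0\qquad\text{if }0<|y|<1/j\ \text{ and }\ |y_i|\ge j\,|y-y_ie_i| .
$$

Let $E_{ij}$ be the set of singular points with this property. Take $x,x'\in E_{ij}$ with $0<|x-x'|<1/j$, labelled so that $\tau(x')\ge\tau(x)$. Then $w(\tau(x),x')=0$. So $y=x'-x$ satisfies $|y_i|<j|y-y_ie_i|$. Thus $E_{ij}$ is locally contained in a Lipschitz graph. By Lemma 6.1, these sets cover $\Sigma$ up to an $\mathcal H^{n-1}$-null set. ∎

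### 6.3 Proof of Theorem 3(c)

This is the endpoint argument for Sard's theorem [B, FFR], used for free boundaries in [Co, CCT].

Put $d=n-1$. By part (b), and since $\Sigma$ is closed in $\mathcal M$, the set $\Sigma$ is a countable union of sets $E\Subset\mathcal M$, each either $\mathcal H^d$-null or a compact subset of a Lipschitz graph. By part (a),

$$
|\tau(x)-\tau(y)|\le C|x-y|^2\qquad(x,y\in E). \tag{6.2}
$$

We claim that for every $\varepsilon\in(0,1)$ we can write $E=\bigcup E_i$, with $\operatorname{diam}E_i\le Cr_i$ and $r_i\le\varepsilon$, where the indices split into two families:

1. $\sum r_i^d\le C$ and $\operatorname{osc}_{E_i}\tau\le\varepsilon r_i^2$;
2. $\sum r_i^d\le\varepsilon$ and $\operatorname{osc}_{E_i}\tau\le Cr_i^2$.

By (6.2), a null set is covered by a family of the second kind. In the other case, identify $E$ with its projection to $\mathbb R^d$. Let $x$ be a density point of $E$ and fix an integer $N$. If $y\in E$ is close enough to $x$, there is a chain of $N$ steps in $E$ from $x$ to $y$, each of length at most $3|x-y|/N$. By (6.2),

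$$
|\tau(x)-\tau(y)|\le 9C|x-y|^2/N .
$$

So $\tau(y)-\tau(x)=o(|y-x|^2)$ on $E$ at each density point. Vitali's theorem gives disjoint balls that form a family of the first kind and cover almost all of $E$. The remainder is null. This proves the claim.

For $n=2,3$ we get

$$
\sum_i(\operatorname{osc}_{E_i}\tau)^{d/2}\le C(\varepsilon^{d/2}+\varepsilon),
$$

so $\mathcal H^{d/2}(\tau(E))=0$. For $n\ge4$, let $J_i$ be the smallest closed interval containing $\tau(E_i)$. Then

$$
\int\sum_ir_i^{d-2}\,\mathbf 1_{J_i}(t)\,dt\le C\varepsilon .
$$

The sets $E_i$ with $t\in J_i$ cover $E\cap\Gamma_t$. Letting $\varepsilon\to0$ and using Fatou's lemma gives $\mathcal H^{d-2}(E\cap\Gamma_t)=0$ for a.e. $t$. ∎

## 7. Proofs of the corollaries

**No waiting time.** Let $B_R(y)\subset\Omega_0$ touch $\partial\Omega_0$ at $x_0$, and let $t_0>0$. Put $d=R-|x-y|$. On the annulus $0<d<\delta$, for $t\le t_0$, consider

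$$
\psi=\frac12\Big(\frac d\delta+\frac{d^2}{\delta^2}\Big)-\min\Big(1,\frac{2(t_0-t)}{t_0}\Big).
$$

For small $\delta$ we have $L\psi\le C+C/\delta-\delta^{-2}\le0$, while $Lw\ge0$ in $\Omega_0$. Also $\psi\le0$ when $d=0$ or $t\le t_0/2$. When $d=\delta$ and $t\ge t_0/2$, we have $\psi\le1$ and $w\ge c>0$.

Lemma 2.1 gives $w\ge c\psi$, so $w(t_0,\cdot)\ge cd/2\delta$ in the annulus. Since $w(t_0,\cdot)$ is $C^1$ and nonnegative, it cannot vanish at $x_0$. Hence $x_0\in\Omega(t_0)$.

**Reflection.** Let $H=\{x\cdot e>\lambda\}$ be a half-space disjoint from $\Omega_0$, and let $x^*$ denote reflection in $\partial H$. We have $Lw\ge-1$ everywhere, with equality in the liquid part of $H$. So Lemma 2.1 gives $w(t,x)\le w(t,x^*)$ for $x\in H$. Varying $\lambda$, we obtain

$$
\partial_ew\le0\quad\text{on }\Big\{x: x\cdot e>\sup_{y\in\Omega_0}y\cdot e\Big\}. \tag{7.1}
$$

**Proof of Corollary 4.** We have shown that $\overline{\Omega_0}\subset\Omega(t)$ for $t>0$, so $\partial\Omega(t)=\Gamma_t$.

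For $0<t_1<t_2$, the set $\{t_1\le\tau\le t_2\}$ is bounded and lies in the closed set $\{w(t_1,\cdot)=0\}\subset O$. By (4.1), it is a compact subset of $\mathcal M$. Hence $\tau(\Sigma)$ is closed in $(0,\infty)$. For $n\le3$ it is a null set, by Theorem 3.

If $\Omega_0$ is convex and $x_0\in\mathcal M$, then (7.1) applies at $x_0$ for a nonempty open set of directions. So the ice at time $\tau(x_0)$ contains a cone with vertex $x_0$. By Theorem 2(b), $x_0\in\mathcal R$. ∎

**Proof of Corollary 5.** Take the weak solution of (S) with $\Omega_0=(-\infty,b)$. By (7.1), the absence of waiting time, and finite propagation,

$$
\Omega(t)=(-\infty,\varphi(t)),\qquad b<\varphi(t)\le b+C\sqrt t .
$$

The ice has density $\frac12$ at $\varphi(t)$, so this point is regular. By Theorem 2, $\varphi\in C^1(0,\infty)$ and $\varphi'=-u_x(t,\varphi(t)-)>0$. Together with Lemma 2.2, Theorem 2 also shows that for $t>0$ the function $u$ is continuous, and $u_x$ is continuous up to the interface.

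*The initial value.* Let $\bar u=G*(ku_0)$. By (3.1), $w=G*(Ku_0)-G*(\chi-\chi_0)$. The last convolution is nondecreasing in time, so $0\le u\le\bar u$.

For bounded $\phi(x)$ we have $|G*(k\phi)|\le\|\phi\|_\infty$, because $k*\ell=1$. For $\phi\in C_b^2$ and $t>0$,

$$
G*(k\phi)-\phi=G*(\mathbf 1_{t>0}\,\phi''),
$$

which tends to zero uniformly as $t\downarrow0$. By approximation, $\bar u(t,\cdot)\to u_0$ uniformly.

For $x<b$, the function $u-\bar u$, extended by zero to $t<0$, solves $L(u-\bar u)=0$. By Lemma 2.2 it is continuous across $t=0$. At points $x\ge b$ we use $0\le u\le\bar u$. Hence $u$ attains its initial value continuously.

*The equation.* Now extend $u$ by $u_0$ to $t\le0$. Then $\mathcal Du=\partial_t^ku$, and $Lu=0$ in $\{t>0,\ x<\varphi(t)\}$. Let $\Lambda=\operatorname{Lip}(u_0)$. Apply Lemma 2.1 to $u-\Lambda(\varphi(T)-x)$ on $(-\infty,T]\times[-R,\varphi(T)]$, with $R$ large. This gives

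$$
u(T,x)\le\Lambda(\varphi(T)-x)_+ ,
$$

and so $\varphi'\le\Lambda$.

For $h>0$, the functions $\pm(u(t,x-h)-u(t,x))-\Lambda h$ can therefore be positive only where $t>0$ and $x<\varphi(t)$. There they solve $Lz=0$, so they are nonpositive by Lemma 2.1. Thus $|u_x|\le\Lambda$. Lemma 2.2, applied to $u_x$, shows that $u_{xx}$ is continuous in the liquid. Since $k*(u-u_0)$ is also continuous, the equation holds pointwise.

*Uniqueness.* Any classical solution has $\varphi'\ge0$, because $u\ge0$. So the continuous function $k*(u-u_0)$ vanishes for $x\ge\varphi(t)$. Integration by parts and the Stefan condition then give (S) for $t>0$, with $\chi=\mathbf 1_{\{x<\varphi(t)\}}$. The bracket in (S) tends to zero in $L^1_{\rm loc}$ as $t\downarrow0$, so the equation extends across $t=0$. Hence $(u,\chi)$ is a weak solution, and Theorem 1 applies. ∎
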